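\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks,bookmarksnumbered]{hyperref}

\numberwithin{equation}{section}

\newcommand{\car}{\curvearrowright}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\qq}{\mathsf q}
\newcommand{\op}{\mathrm{op}}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[W$^*$-superrigidity for actions on tori]{W$^*$-superrigidity for actions of orthogonal lattices on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\qq$ be an integral quadratic form of signature $(r,d-r)$, where $r\ge 2$ and either $d\ge 2r+2$, or $d=2r+1$ and $r$ is even. We prove that the linear action on $\mathbb T^d$ of the associated higher rank lattice $\Gamma$ is W$^*$-superrigid: every free ergodic probability measure preserving action whose II$_1$ factor is isomorphic to $L^\infty(\mathbb T^d)\rtimes\Gamma$ is virtually conjugate to it, and is conjugate to it when $d$ is odd. Moreover, the II$_1$ factor of any ergodic extension of $\Gamma\car\mathbb T^d$ has a unique group measure space Cartan subalgebra, up to unitary conjugacy.
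\end{abstract}

\maketitle

\section{Introduction}

A free ergodic probability measure preserving (pmp) action $\Gamma\car (X,\mu)$ is called {\it W$^*$-superrigid} if it can be reconstructed from the II$_1$ factor $M=L^\infty(X)\rtimes\Gamma$. By \cite{Si55,FM77}, the inclusion $L^\infty(X)\subset M$ carries the same information as the orbit equivalence relation. A reconstruction therefore has two stages: one has to find $L^\infty(X)$ inside $M$, and then recover the action from its orbits.

The second stage was first achieved by A. Furman \cite{Fu99}, who built on R. Zimmer's cocycle superrigidity \cite{Zi84}. His basic examples are the linear actions of higher rank lattices on tori. W$^*$-superrigid actions were found a decade later by J. Peterson \cite{Pe09} and by S. Popa and S. Vaes \cite{PV09}, and many families are now known, see \cite{Io10,HPV10,Bo12,CIK13} and the survey \cite{Io17}. In these works the first stage relies either on a negative curvature property of the group, or on a deformation of the action, as for Bernoulli and Gaussian actions.

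Neither is available for Furman's examples. If $\Gamma<SL_d(\mathbb Z)$ is a higher rank lattice acting irreducibly on $\mathbb R^d$, then $L^\infty(\mathbb T^d)\rtimes\Gamma$ has property (T), and $\Gamma$ is not weakly amenable, so the uniqueness theorems of \cite{PV11,PV12} do not apply. R. Boutonnet, A. Ioana and J. Peterson \cite{BIP18} obtained a uniqueness theorem for higher rank lattices among weakly compact Cartan subalgebras. It applies to compact actions (see also \cite{IM19}), but $L^\infty(\mathbb T^d)$ is not weakly compact. The recent preprint \cite{OAI26} concerns the twisted group factors of the lattices themselves. To our knowledge, the question of W$^*$-superrigidity has remained open for every linear action of a higher rank lattice on a torus.

In this paper we answer this question for the standard actions of orthogonal lattices. We need the following terminology.

\begin{definition}
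\leavevmode
\begin{itemize}
\item Two free ergodic pmp actions $\Gamma\car X$ and $\Lambda\car Y$ are {\it virtually conjugate} if they are induced from actions $\Gamma_0\car X_0$ and $\Lambda_0\car Y_0$ of finite index subgroups, and there are finite normal subgroups $\Gamma_1<\Gamma_0$ and $\Lambda_1<\Lambda_0$ such that $\Gamma_0/\Gamma_1\car X_0/\Gamma_1$ is conjugate to $\Lambda_0/\Lambda_1\car Y_0/\Lambda_1$.
\item A group is {\it $r$-large} if it contains $r$ pairwise commuting non-amenable subgroups.
\end{itemize}
\end{definition}

\begin{main}\label{A}
Let $\qq$ be a non-degenerate integral quadratic form on $\mathbb Z^d$ of signature $(r,d-r)$, with $r\ge 2$. Assume that $d\ge 2r+2$, or that $d=2r+1$ and $r$ is even. Let $\Gamma$ be a finite index subgroup of $SO(\qq,\mathbb Z)\cap SO(\qq,\mathbb R)^\circ$ and put $M=L^\infty(\mathbb T^d)\rtimes\Gamma$.\\
Let $\Lambda\car Y$ be any free ergodic pmp action of any countable group such that $M^t\cong L^\infty(Y)\rtimes\Lambda$, for some $t>0$.

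Then $\Lambda\car Y$ is virtually conjugate to $\Gamma\car\mathbb T^d$. Moreover, if $d$ is odd, then:
\begin{enumerate}
\item $t$ is an integer. In particular, $M$ has trivial fundamental group.
\item If $t=1$, then $\Lambda\car Y$ is conjugate to $\Gamma\car\mathbb T^d$.
\end{enumerate}
\end{main}

The smallest examples are the actions on $\mathbb T^5$ coming from forms of signature $(2,3)$. Theorem \ref{A} is a consequence of the following uniqueness result, which allows arbitrary extensions of the torus.

\begin{main}\label{B}
Let $G=SO(r,d-r)^\circ$ with $d>2r\ge 2$, or $G=Sp(d,\mathbb R)$ with $d=2r$, and let $\Gamma<G$ be a Zariski dense discrete subgroup. Let $\Gamma$ act faithfully by automorphisms on a torus $\mathbb T$ with dual group $V$, and assume that the elements of $V$ with $r$-large stabilizer span $V\otimes\mathbb Q$. Let $\Gamma\car (X,\mu)$ be an ergodic pmp action which has $\Gamma\car(\mathbb T,\mathrm{Haar})$ as a quotient, and put $M=L^\infty(X)\rtimes\Gamma$.

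If $M^t=L^\infty(Y)\rtimes\Lambda$, for some $t>0$ and some free ergodic pmp action $\Lambda\car Y$, then $L^\infty(Y)$ is unitarily conjugate to $L^\infty(X)^t$.
\end{main}

The hypothesis on $\Gamma\car\mathbb T$ holds in the following cases:
\begin{itemize}
\item the actions of Theorem \ref{A}, as shown in Section \ref{S:proof},
\item $\Gamma<Sp(2r,\mathbb Z)$ is torsion-free of finite index, $r\ge 2$, and $V\subset\wedge^2\mathbb Z^{2r}$ is the kernel of contraction with the symplectic form. Here $V\otimes\mathbb Q$ is irreducible and, in a symplectic basis, $e_1\wedge f_1-e_2\wedge f_2$ is fixed by $SL_2(\mathbb Z)^r$.
\end{itemize}

We stress that the action $SL_n(\mathbb Z)\car\mathbb T^n$, $n\ge 3$, is not covered, because its characters have stabilizers that are too small for our method. We also make no claim about Cartan subalgebras which do not come from a group action.

To pass from Theorem \ref{B} to Theorem \ref{A} we use \cite[Theorem A]{Fu99}, in the following form.

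\begin{theorem}[\!\!\cite{Fu99}]\label{furman}
Let $\Gamma$ be a lattice in a connected simple Lie group $G$ with finite center and real rank at least $2$. Let $\Gamma\car X$ be a free ergodic pmp action with no quotient of the form $\Gamma\car \mathrm{Ad}(G)/\Gamma'$, where $\Gamma'<\mathrm{Ad}(G)$ is a lattice.

Then every free ergodic pmp action which is stably orbit equivalent to $\Gamma\car X$ is virtually conjugate to it.
\end{theorem}

{\bf Comments on the proof of Theorem \ref{B}.}
We follow the strategy that D. Drimbe used for product actions in \cite{Dr19}. One applies the comultiplication of the unknown group $\Lambda$, locates the image of a subalgebra by means of its large commutant, and then produces commuting subgroups of $\Lambda$ with A. Ioana's ultrapower technique \cite{Io11} (see also \cite{KV15,DHI16}).

Suppose that $t=1$ and $X=\mathbb T$, and write $M=A\rtimes\Gamma=B\rtimes\Lambda$. Let $\Delta(bv_\lambda)=bv_\lambda\otimes v_\lambda$ be the comultiplication of \cite{PV09}. In \cite{Dr19}, images under $\Delta$ are located by relative strong solidity, which higher rank lattices do not satisfy. Our substitute is Theorem \ref{solid}. To a sequence of unitaries we attach the set of singular value gaps which become infinite along its Fourier support. Each non-amenable group commuting with the sequence allows us to create a further infinite gap. Since $G$ has only $r$ independent gaps, the assumption on stabilizers gives
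\begin{equation}\label{i1}
\Delta(A)\prec^s_{M\bar\otimes M}M\bar\otimes A.
\end{equation}
This step uses boundary amenability and local reflexivity as in N. Ozawa's solidity theorem \cite{Oz03} (see also \cite{OP03}), and partial flags as in \cite{BIP18}.

Next, we run the ultrapower technique repeatedly on \eqref{i1}, each time inside the centralizer obtained before. As $\Lambda$ is not $(r+1)$-large, the process stops and gives
\begin{equation}\label{i2}
A\prec_M B\rtimes\Sigma,\ \text{ for an amenable subgroup }\Sigma<\Lambda.
\end{equation}

Finally, \eqref{i2} forces the Fourier supports of $B$ to preserve a field of probability measures on projective space. Because $B$ is regular, they preserve all translates of this field at once, and Zariski density gives $B\prec_M A$ (Theorem \ref{hull}). This use of regularity is modeled on \cite{HPV10}, and the conclusion is related to the results on normal subrelations in \cite{FSZ89}.

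\section{Preliminaries}

\subsection{Terminology}
All groups are countable or Lie groups, apart from unitary groups. Except for ultrapowers, tracial von Neumann algebras $(M,\tau)$ have separable predual. We write $\cU(M)$ for the unitary group and $E_P$ for the trace preserving conditional expectation onto $P$. Corners carry the restricted trace. For a free ultrafilter $\omega$ on $\mathbb N$, $M^\omega$ is the tracial ultrapower. We denote by $A^t\subset M^t$ the amplification of a Cartan inclusion, and by $C_\Sigma(F)$ the centralizer of $F$ in $\Sigma$.

Let $\cM=N\rtimes\Gamma$ be a tracial crossed product, with action $\sigma$ and canonical unitaries $u_g$. For $F\subset\Gamma$, let $P_F$ be the orthogonal projection of $L^2(\cM)$ onto the closed span of $\bigcup_{g\in F}Nu_g$. A bounded set $\mathcal S\subset\cM$ is {\it tight} if for every $\varepsilon>0$ there is a finite $F\subset\Gamma$ such that $\|x-P_F(x)\|_2\le\varepsilon$, for all $x\in\mathcal S$.

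Equivalently, every sequence in $\mathcal S$ defines an element of the von Neumann subalgebra $N^\omega\rtimes\Gamma\subset\cM^\omega$. It follows that finite unions and finite products of tight sets are tight.

\subsection{Intertwining-by-bimodules}
We use S. Popa's criterion \cite[Theorem 2.1 and Corollary 2.3]{Po03}.

\begin{theorem}[\!\!\cite{Po03}]\label{corner}
Let $P\subset pMp$ and $Q\subset M$ be von Neumann subalgebras of a tracial von Neumann algebra, and let $\cU<\cU(P)$ be a subgroup which generates $P$. The following are equivalent:
\begin{enumerate}
\item There are a projection $e\in P$, a normal $*$-homomorphism $\theta:ePe\to Q$, not necessarily unital, and a non-zero partial isometry $w\in eM\theta(e)$ with $aw=w\theta(a)$, for all $a\in ePe$.
\item No sequence $a_n\in\cU$ satisfies $\|E_Q(xa_ny)\|_2\to0$, for all $x,y\in M$.
\end{enumerate}
\end{theorem}

In this case we write $P\prec_MQ$. We write $P\prec_M^sQ$ if $Pp'\prec_MQ$ for all non-zero projections $p'\in P'\cap pMp$. When $P$ is abelian, we extend $\theta$ to $P$ by $\theta(a)=\theta(ae)$, so that $aw=w\theta(a)$, for all $a\in P$.

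\begin{lemma}\label{facts}
Let $P\subset pMp$ and $\cU$ be as in Theorem \ref{corner}, with $M$ a II$_1$ factor.
\begin{enumerate}
\item Let $M=B\rtimes\Lambda$ and assume that $P$ is regular in $pMp$ and $P\prec_MB\rtimes\Sigma$. Then for every $\varepsilon>0$ there is a finite union $E$ of sets $g\Sigma h$ such that $\|a-P_E(a)\|_2\le\varepsilon$, for all $a\in\cU$, \emph{\cite[Lemma 2.4]{DHI16}, \cite[Lemma 2.5]{Va10}}.
\item Let $M=B\rtimes\Lambda$ and let $E$ be a finite union of sets $g_i\Sigma_ih_i$, where $P\nprec_MB\rtimes\Sigma_i$ for all $i$. Then $\inf_{a\in\cU}\|P_E(a)\|_2=0$, \emph{\cite[proof of Theorem 4.3]{IPP05}}.
\item If $A,B\subset M$ are Cartan subalgebras and $B\prec_MA$, then they are unitarily conjugate, \emph{\cite[Theorem A.1]{Po01}}.
\end{enumerate}
\end{lemma}

\subsection{Singular values and flags}\label{S:flags}
From now on $G<SL_d(\mathbb R)$ is one of the groups of Theorem \ref{B}, in its standard realization, and $\Gamma<G$ is discrete and Zariski dense.

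For each $g\in\Gamma$ fix a decomposition $g=k(g)a(g)k'(g)$, where $k(g),k'(g)\in O(d)$ and $a(g)$ is diagonal with entries $a_1\ge\dots\ge a_d>0$. The {\it gaps} of $g$ are $\alpha_j(g)=\log(a_j/a_{j+1})$, $1\le j<d$. We extend $k$ and $\alpha_j$ continuously to the Stone--\v Cech compactification $\beta\Gamma$, with values in $O(d)$ and $[0,\infty]$. For $I\subset\{1,\dots,d-1\}$ and $R>0$, put
\begin{align*}
Z_I&=\{z\in\beta\Gamma\mid \alpha_j(z)=\infty\text{ exactly when }j\in I\},\\
Z_{I,R}&=\{z\in Z_I\mid\alpha_j(z)\le R\text{ for all }j\notin I\}.
\end{align*}
Multiplication by a fixed matrix changes the gaps by a bounded amount. Hence the Borel sets $Z_I$ are invariant under left and right translations. Since $\Gamma$ is discrete, $Z_\emptyset=\Gamma$.

On $G$ we have $\alpha_j=\alpha_{d-j}$, and $\alpha_j=0$ for $r<j<d-r$. So a set $I$ with $Z_I\ne\emptyset$ is determined by $I\cap\{1,\dots,r\}$. Consequently,
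\begin{equation}\label{chain}
\text{if }\ \emptyset\ne I_1\subsetneq\dots\subsetneq I_l\ \text{ and all }Z_{I_i}\text{ are non-empty, then }l\le r.
\end{equation}

Let $\mathcal F$ be the space of complete flags in $\mathbb R^d$ and $\nu$ its $O(d)$-invariant probability measure. Let $K_I<O(d)$ be the block diagonal group which stabilizes the partial flag $(\mathbb R^j)_{j\in I}$. It acts transitively on the set $\mathcal F_I$ of complete flags refining this partial flag. Let $\nu^I$ be the $K_I$-invariant probability measure on $\mathcal F_I$. For $z\in\beta\Gamma$, define
$$
\nu_z=\lim_{g\to z}g\nu\quad\text{(weak$^*$ limit)}\qquad\text{and}\qquad\nu_z^I=k(z)\nu^I .
$$
Note that $\nu_{gz}=g\nu_z$. The measures $\nu_z$ are points of Furstenberg's compactification \cite{Fur63}, and the next lemma records two classical facts about it.

\begin{lemma}\label{flags}
Let $I\subset\{1,\dots,d-1\}$ and $R>0$. Then the following hold:
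\begin{enumerate}
\item $\nu^I_{zs}=\nu_z^I$, for all $z\in Z_I$ and $s\in\Gamma$.
\item There is $c_R>0$ such that $\nu_z\ge c_R\,\nu_z^I$, for all $z\in Z_{I,R}$.
\end{enumerate}
\end{lemma}

{\it Proof.} (1) Let $j\in I$. As $g\to z$, the operators $\wedge^jg/\|\wedge^jg\|$ converge to a rank one operator with range $\wedge^j(k(z)\mathbb R^j)$. Right multiplication by $\wedge^js$ does not change this range. Thus $k(zs)\mathbb R^j=k(z)\mathbb R^j$, for all $j\in I$, and so $k(zs)\in k(z)K_I$.

(2) Write $a(g)=b(g)l(g)$, where $b(g)$ is obtained from $a(g)$ by replacing each diagonal entry with the largest entry in its block. For $g$ near $z$, the diagonal entries of $l(g)$ lie in $[e^{-d(R+1)},1]$. The Radon--Nikodym cocycle of $\nu$ is continuous and positive on $GL_d(\mathbb R)\times\mathcal F$. So $l(g)\nu\ge c_R\nu$, with $c_R>0$ depending only on $R$ and $d$. Hence $g\nu\ge c_R\,k(g)b(g)\nu$.

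It remains to see that $b(g)\nu\to\nu^I$. The limit is $K_I$-invariant, since $b(g)$ commutes with $K_I$. For $j\in I$, we have $b(g)W\to\mathbb R^j$, uniformly on compact sets of $j$-planes $W$ transverse to $(\mathbb R^j)^\perp$. Almost every flag is transverse in this sense. So the limit is supported on $\mathcal F_I$, and therefore equals $\nu^I$.
\hfill$\blacksquare$

We also need two standard results.

\begin{lemma}\label{standard}
The following hold:
\begin{enumerate}
\item For every finite $F\subset\Gamma$ and $\varepsilon>0$ there are a finite $E\subset\Gamma$ and a continuous map $\zeta:\mathcal F\to\mathrm{Prob}(E)$ with $\|\zeta(g\xi)-g\zeta(\xi)\|_1\le\varepsilon$, for all $g\in F$ and $\xi\in\mathcal F$. In particular, $\Gamma$ is exact, \emph{\cite[Sections 4.3 and 5.4]{BO08}}.
\item Let $W$ be a finite dimensional real algebraic representation of $G$. Every $\Gamma$-invariant probability measure on a Grassmannian of $W$ is supported on the $G$-invariant subspaces, \emph{\cite[Section 3.2]{Zi84}}.
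\end{enumerate}
\end{lemma}

Part (2) holds because the stabilizer of such a measure is real algebraic and $G$ is generated by unipotent one-parameter subgroups.

\section{From commuting subgroups to tightness}

Let $\Gamma\car(N,\tau)$ be a trace preserving action and put $\cM=N\rtimes\Gamma$. We assume that $N$ has a weakly dense, $\Gamma$-invariant, unital, exact C$^*$-subalgebra $N_0$. Let $Q\subset f\cM f$ be a von Neumann subalgebra with unit $f$ such that
\begin{equation}\label{coarse}
\Big\|\sum_i n_i\xi y_i\Big\|_2\le\Big\|\sum_in_i\otimes y_i^{\op}\Big\|_{\min}\|\xi\|_2,
\end{equation}
for all finite families $n_i\in N_0$, $y_i\in Q$ and all $\xi\in L^2(\cM)$. We call a countable subgroup $H<\cU(Q)$ a {\it Haar subgroup} if $\tau(h)=0$, for all $h\in H\setminus\{f\}$.

\begin{theorem}\label{solid}
Let $H_1,\dots,H_l<\cU(Q)$ be pairwise commuting non-amenable Haar subgroups.

Then $l\le r$. If $l=r$, then the unitaries of $f\cM f$ which commute with $H_1,\dots,H_r$ form a tight set.
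\end{theorem}

We first set up some notation. Let $\cH$ be the Hilbert space ultrapower of $L^2(\cM)$ along $\omega$. It contains $L^2(\cM^\omega)$. The algebra $\ell^\infty(\Gamma)=C(\beta\Gamma)$ acts on $L^2(\cM)$ by $\varphi\cdot(nu_g)=\varphi(g)nu_g$, and hence on $\cH$. By the spectral theorem, bounded Borel functions on $\beta\Gamma$ act on $\cH$ as well. They commute with the left and right actions of $N$, and the left and right actions of $u_g$ implement translations of $\beta\Gamma$.

For $w=(w_n)\in\cM^\omega$, let $m_w$ be the spectral measure of $w$ on $\beta\Gamma$. Thus $m_w(\overline F)=\lim_\omega\|P_F(w_n)\|_2^2$, for all $F\subset\Gamma$.

Let $\mathcal R$ be the algebra of right translation invariant bounded Borel functions on $\beta\Gamma$, and let $\cH_1$ be the closed span of $\mathcal R\cdot L^2(\cM^\omega)$. This space is invariant under left multiplication by $N$ and by the $u_g$. The right action of $\cM$ on $\cH$ is not normal, so we replace it as follows.

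\begin{lemma}\label{right}
The formula $\rho(y)(b\cdot\xi)=b\cdot(\xi y)$, where $b\in\mathcal R$, $\xi\in L^2(\cM^\omega)$ and $y\in\cM$, defines a $*$-representation of $\cM^{\op}$ on $\cH_1$. It commutes with the left actions of $N$ and $\Gamma$, and the resulting representation of $N_0\odot Q^{\op}$ is continuous for the minimal norm.
\end{lemma}

{\it Proof.} Take $b_1,\dots,b_k\in\mathcal R$ and let $T_{ij}$ be the compression of $\bar b_ib_j$ to $L^2(\cM^\omega)$. Then $T_{ij}$ commutes with the left action of $N$ and with the right actions of $N$ and $\Gamma$. Since $L^2(\cM^\omega)$ is a normal bimodule, $T_{ij}$ commutes with the right action of $\cM$. The matrix $T=(T_{ij})$ is positive, and
$$
\Big\|\sum_jb_j\cdot\xi_j\Big\|=\|T^{1/2}(\xi_j)_j\|,\quad\text{for all }\xi_j\in L^2(\cM^\omega).
$$
This identifies $\sum_jb_j\cdot L^2(\cM^\omega)$ isometrically with an $N$-$\cM$-subbimodule of $L^2(\cM^\omega)^{\oplus k}$, on which the right action is given by the formula for $\rho$. So $\rho$ is a well defined $*$-representation. Inequality \eqref{coarse} passes to $L^2(\cM^\omega)$, and hence to $\cH_1$. The commutation relations follow from the formula.
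\hfill$\blacksquare$

\begin{lemma}\label{push}
Let $H<\cU(Q)$ be a non-amenable Haar subgroup and let $w\in\cU(f\cM^\omega f)$ commute with $H$. Then, for all $I$ and $R$,
$$
m_{hw}(Z_I)=m_w(Z_I)\ \text{ for all }h\in H,\qquad\text{and}\qquad\inf_{h\in H}m_{hw}(Z_{I,R})=0.
$$
\end{lemma}

{\it Proof.} Since $1_{Z_I}\in\mathcal R$, we have $1_{Z_I}\cdot(hw)=\rho(h)(1_{Z_I}\cdot w)$. This gives the first assertion.

Fix $\delta>0$. As $H$ is a Haar subgroup, $h\mapsto h\otimes(h^*)^{\op}$ generates a copy of $L(H)$. By Kesten's criterion, we can find $h_1,\dots,h_k\in H$, possibly with repetitions, such that $\|\sum_ih_i\otimes(h_i^*)^{\op}\|_{\min}\le\delta k$.

The algebra $N_0\rtimes_r\Gamma$ is exact, hence locally reflexive \cite[Theorem 10.2.9 and Corollary 9.4.1]{BO08}. Thus the inclusion of $\mathrm{span}\{h_i\}$ in $\cM$ is a pointwise ultraweak limit of complete contractions with values in $N_0\rtimes_r\Gamma$. Taking convex combinations and then a small norm perturbation, we obtain $x_i\in N_0\rtimes_{\rm alg}\Gamma$ such that
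\begin{equation}\label{lr}
\|x_i-h_i\|_2\le\delta\quad\text{and}\quad\Big\|\sum_ix_i\otimes(h_i^*)^{\op}\Big\|_{\min}\le2\delta k.
\end{equation}

Let $F\subset\Gamma$ be a finite set containing the supports of the $x_i$. Take $\zeta$ as in Lemma \ref{standard}(1), for an $\varepsilon>0$ to be chosen below. For $s\in\Gamma$ and $z\in\beta\Gamma$, define
$$
\varphi_s(z)=\Big(\int\zeta(\xi)(s)\,d\nu_z(\xi)\Big)^{1/2},\quad
\psi_s(z)=1_{Z_I}(z)\Big(\int\zeta(\xi)(s)\,d\nu^I_z(\xi)\Big)^{1/2}.
$$
Only finitely many of these functions are non-zero, $\sum_s\varphi_s^2=1$ and $\sum_s\psi_s^2=1_{Z_I}$. By Lemma \ref{flags},
\begin{equation}\label{overlap}
\psi_s\in\mathcal R\quad\text{and}\quad\sum_s\varphi_s\psi_s\ge c_R^{1/2}\,1_{Z_{I,R}}.
\end{equation}
Define contractions $U,W:\cH\to\cH\otimes\ell^2(\Gamma)$ by
$$
U\eta=\sum_s(\varphi_s\cdot\eta)\otimes\delta_s\qquad\text{and}\qquad W\eta=\sum_s(\psi_s\cdot\eta)\otimes\delta_s .
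$$
Then $Ww\in\cH_1\otimes\ell^2(\Gamma)$ and $W(wh_i)=(\rho(h_i)\otimes1)Ww$.

Let $\pi(nu_g)=nu_g\otimes\lambda_g$, where $\lambda$ is the left regular representation. For $g\in F$, the identity $\nu_{gz}=g\nu_z$ gives
$$
\sum_s|\varphi_{gs}(gz)-\varphi_s(z)|^2\le\int\|\zeta(g\xi)-g\zeta(\xi)\|_1\,d\nu_z(\xi)\le\varepsilon .
$$
Therefore $\|U(nu_gw)-\pi(nu_g)Uw\|\le\varepsilon^{1/2}\|n\|$. Choose $\varepsilon$ so that $\|U(x_iw)-\pi(x_i)Uw\|\le\delta$, for all $i$. Then $\|U(h_iw)-\pi(x_i)Uw\|\le2\delta$. Using \eqref{overlap} and $h_iw=wh_i$, we get
\begin{equation}\label{est}
\begin{aligned}
c_R^{1/2}\sum_im_{h_iw}(Z_{I,R})&\le\sum_i\langle U(h_iw),W(wh_i)\rangle\\
&\le2\delta k+\Big|\sum_i\langle\pi(x_i)Uw,(\rho(h_i)\otimes1)Ww\rangle\Big|.
\end{aligned}
\end{equation}

The subspace $\cH_1\otimes\ell^2(\Gamma)$ reduces $\pi$. So the last term in \eqref{est} is at most the norm of $\sum_i\pi(x_i)(\rho(h_i^*)\otimes1)$ on this subspace. Conjugate by the unitary $\sum_su_s\otimes e_{ss}$, which commutes with $\rho\otimes1$. This turns $\pi(x)$ into the matrix $(E_N(u_g^*xu_s))_{g,s\in\Gamma}$. The finite compressions of this matrix define unital completely positive maps from $N_0\rtimes_r\Gamma$ to matrix algebras over $N_0$. By Lemma \ref{right} and \eqref{lr}, the norm in question is at most $2\delta k$.

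Hence $m_{h_iw}(Z_{I,R})\le4\delta c_R^{-1/2}$, for some $i$. Since $\delta$ is arbitrary, the lemma follows.
\hfill$\blacksquare$

{\it Proof of Theorem \ref{solid}.} We start with the following claim.

{\bf Claim.} Let $w=(w_n)$ be a sequence of unitaries of $f\cM f$ commuting with $H_i,\dots,H_l$, and assume that $m_w(Z_I)>0$. Then there are a set $I'\supsetneq I$ and a sequence $w'$ of unitaries of $f\cM f$ commuting with $H_{i+1},\dots,H_l$ such that $m_{w'}(Z_{I'})>0$.

{\it Proof of the Claim.} Put $c=m_w(Z_I)$. For $k\ge1$, let
$$
O_k=\{g\in\Gamma\mid\alpha_j(g)>k\text{ for all }j\in I\text{ and for some }j\notin I\}.
$$
The closure $\overline{O_k}\subset\beta\Gamma$ contains $Z_I\setminus Z_{I,k}$. By Lemma \ref{push}, there is $h_k\in H_i$ with $m_{h_kw}(\overline{O_k})>c/2$. So we can choose $n_k$ such that $w_k'=h_kw_{n_k}$ satisfies $\|P_{O_k}(w'_k)\|_2^2>c/2$.

The sets $O_k$ decrease, so $m_{w'}(\overline{O_k})\ge c/2$ for every $k$. Since $\bigcap_k\overline{O_k}\subset\bigcup_{I'\supsetneq I}Z_{I'}$, the claim follows.
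\hfill$\square$

Apply the Claim $l$ times, starting from the constant sequence $f$ and $I=\emptyset$. By \eqref{chain}, we obtain $l\le r$.

Suppose that $l=r$ and that the set in the statement is not tight. Then it contains a sequence $w$ with $m_w(\beta\Gamma\setminus\Gamma)>0$, so $m_w(Z_I)>0$ for some $I\ne\emptyset$. Now $r$ applications of the Claim give a chain of $r+1$ non-empty sets, which contradicts \eqref{chain}.
\hfill$\blacksquare$

\section{From amenable subalgebras to conjugacy of Cartan subalgebras}

The next result shows that two Cartan subalgebras are conjugate once they lie, up to intertwining, in a common amenable algebra. We keep the assumptions on $\Gamma$ from Section \ref{S:flags}.

\begin{theorem}\label{hull}
Let $\Gamma\car(X,\mu)$ be an ergodic pmp action with a free quotient $\Gamma\car X'$. Put $A_0=L^\infty(X')\subset A=L^\infty(X)$ and $M=A\rtimes\Gamma$. Let $\cN$ be a II$_1$ factor, $B\subset\cN$ a Cartan subalgebra and $p\in B$ a projection such that $M=p\cN p$.

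Suppose that $A_0\prec_{\cN}D$, for an amenable von Neumann algebra $D$ with $B\subset D\subset\cN$. Then $Bp\prec_MA$.
\end{theorem}

{\it Proof.} Take $\theta:A_0\to D$ and a non-zero partial isometry $w\in p\cN e$, where $e=\theta(1)$, such that $aw=w\theta(a)$, for all $a\in A_0$. Freeness gives $A_0'\cap M=A$. Hence $ww^*=1_{X_0}$, for a non-null set $X_0\subset X$. Let $\mathbb P$ be the projective space of $\mathbb R^d$.

{\bf Claim 1.} After multiplying $w$ on the right by a unitary in $\theta(A_0)'\cap e\cN e$, we can find a measurable family $(\eta_x)_{x\in X}$ of measures on $\mathbb P$, of mass $1_{X_0}(x)$, such that $wDw^*$ is contained in
$$
\mathcal E=\Big\{\sum_gc_gu_g\in M\ \Big|\ \eta_x=g\eta_{g^{-1}x}\text{ a.e. on }\{c_g\ne0\},\text{ for all }g\in\Gamma\Big\}.
$$

{\it Proof of Claim 1.} For $g\in\Gamma$, let
$$
D_g=\{y\in eDe\mid y\theta(a)=\theta(\sigma_g(a))y,\text{ for all }a\in A_0\}.
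$$
Then $D_gD_h\subset D_{gh}$ and $D_g^*=D_{g^{-1}}$. If $g\ne1$, then $A_0$ has a partition of unity into projections $a$ with $a\sigma_g(a)=0$, and so $\tau$ vanishes on $D_g$. Therefore the von Neumann algebra $\mathcal P$ generated by the $D_g$ satisfies $L^2(\mathcal P)=\bigoplus_g\overline{D_g}$.

Fix $\xi_0\in\mathbb P$. For $\varphi\in C(\mathbb P)$, let $T_\varphi$ act on $\overline{D_g}$ as the scalar $\varphi(g\xi_0)$. Since $\mathcal P$ is amenable, there is a conditional expectation $\mathbb E:\mathbb B(L^2(\mathcal P))\to\mathcal P$. The unital positive map $\Phi(\varphi)=\mathbb E(T_\varphi)$ satisfies
\begin{equation}\label{equiv}
y\Phi(\varphi)=\Phi(\varphi\circ g^{-1})y,\quad\text{for all }y\in D_g.
\end{equation}
In particular, $\Phi(\varphi)$ commutes with $D_1\supset\theta(A_0)$, and thus lies in the center $C$ of $D_1$.

Put $P=\theta(A_0)'\cap e\cN e$. Since $wPw^*\subset A_0'\cap M=A$, the projection $w^*w$ is abelian in $P$. If $z$ is its central support, then $Pz$ is finite of type I, so any two maximal abelian subalgebras of $Pz$ are unitarily conjugate \cite{Ka84}. Apply this to one containing $w^*w$ and one containing $Cz$. We may thus assume that $w^*w$ commutes with $C$.

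Define $\eta_x$ by $\int\varphi\,d\eta_x=(w\Phi(\varphi)w^*)(x)$. If $y\in D_g$, then $wyw^*u_g^*$ commutes with $A_0$, so $wyw^*=cu_g$ with $c\in A$. By \eqref{equiv},
$$
c\,\sigma_g(w\Phi(\varphi)w^*)=c\,w\Phi(\varphi\circ g^{-1})w^*,\quad\text{for all }\varphi\in C(\mathbb P).
$$
This says that $cu_g\in\mathcal E$.

Now let $y\in eDe$ be arbitrary and let $g\in\Gamma$. The element $y'$ of minimal $2$-norm in the closed convex hull of $\{\theta(\sigma_g(a))y\theta(a^*)\mid a\in\cU(A_0)\}$ belongs to $D_g$. Moreover, $wy'w^*$ and $wyw^*$ have the same Fourier coefficient at $g$. Hence $wyw^*\in\mathcal E$.
\hfill$\square$

Let $\mathcal V\subset L^2(\cN^\omega)$ be the closed span of the elements $(c_n)_n\,y$, where $(c_n)_n$ is a bounded sequence in $\mathcal E$ and $y\in p\cN$. It is a right $\cN$-module.

{\bf Claim 2.} $1_{X_0}yb\in\mathcal V$, for all $y\in\cN$ and $b\in B^\omega$.

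{\it Proof of Claim 2.} Let $\mathcal J=\{y\in\cN\mid yB^\omega\subset\mathcal V\}$. This is a $\|\cdot\|_2$-closed subspace of $\cN$. If $u$ normalizes $B$, then $yub=y(ubu^*)u$, so $\mathcal Ju\subset\mathcal J$. Since $B$ is regular, $\mathcal J$ is a right ideal. Thus it suffices to show that $w\in\mathcal J$.

The projection $z'=\bigvee_{u\in\cU(D)}uw^*wu^*$ commutes with $D$ and satisfies $wz'=w$. It lies in the $\|\cdot\|_2$-closed span of the elements $uw^*y$, with $u\in\cU(D)$ and $y\in p\cN$. So, for $b=(b_n)\in B^\omega$, the element $wb=wbz'$ lies in the closed span of the elements $(wb_nuw^*)_n\,y$. These belong to $\mathcal V$ by Claim 1.
\hfill$\square$

Let $\mathrm{Fr}\subset\mathbb P^{d+1}$ be the open set of projective frames, i.e. of tuples in which any $d$ points are linearly independent. The group $PGL_d(\mathbb R)$ acts simply transitively on $\mathrm{Fr}$, so $\Gamma$ acts properly on it. For $g\in\Gamma$ and $\mathbf g=(g_0,\dots,g_d)\in\Gamma^{d+1}$, put
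$$
\eta_x^g=g\eta_{g^{-1}x}\qquad\text{and}\qquad\kappa_x^{\mathbf g}=(\eta_x^{g_0}\otimes\dots\otimes\eta_x^{g_d})_{|\mathrm{Fr}}.
$$

{\bf Claim 3.} For almost every $x\in X$ there is $\mathbf g$ such that $\kappa_x^{\mathbf g}\ne0$.

{\it Proof of Claim 3.} Let $L_x=\bigcup_g\mathrm{supp}\,\eta_x^g$. Then $L_{\gamma x}=\gamma L_x$, and $L_x\neq\emptyset$ almost everywhere by ergodicity. For each $n$, the space of homogeneous polynomials of degree $n$ which vanish on $L_x$ depends measurably and equivariantly on $x$. By Lemma \ref{standard}(2), it is $G$-invariant for almost every $x$. So the Zariski closure of $L_x$ contains a $G$-orbit.

As $G$ is connected and irreducible on $\mathbb R^d$, no $G$-orbit lies in a finite union of hyperplanes. The same is therefore true of $L_x$. We can now choose, one at a time, $d+1$ points of $L_x$ which form a frame. Since $\mathrm{Fr}$ is open, the claim follows.
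\hfill$\square$

By Claim 3, there are $\mathbf g$, a compact set $K\subset\mathrm{Fr}$ and $\delta,\varepsilon>0$ such that $X_1=\{x\mid\kappa_x^{\mathbf g}(K)>\delta\}$ has measure at least $3\varepsilon$.

Assume that $Bp\nprec_MA$. Then there are unitaries $b_n=\sum_\gamma b_{n,\gamma}u_\gamma\in Bp$ with $\|b_{n,\gamma}\|_2\to0$, for every $\gamma\in\Gamma$. Let $\mu_n$ be the probability measure on $X\times\Gamma$ with density $|b_{n,\gamma}(x)|^2$. Since $b_nb_n^*=b_n^*b_n=p$, both $x$ and $\gamma^{-1}x$ have distribution $\mu$ under $\mu_n$.

Put $b=(b_n)$ and let $g\in\Gamma$. By Claim 2, $1_{X_0}u_g^*b\in\mathcal Vp$. As $\mathcal EA\subset\mathcal E$, this element is a $\|\cdot\|_2$-limit of finite sums $\sum_sc^su_s^*$, where each $c^s$ is a bounded sequence in $\mathcal E$. Compare the Fourier coefficients of index $g^{-1}\gamma$ at a point $g^{-1}x\in X_0$. The coefficient of $1_{X_0}u_g^*b_n$ is $b_{n,\gamma}(x)$, while that of $c^s_nu_s^*$ vanishes unless $\eta_x^g=\gamma\eta^s_{\gamma^{-1}x}$.

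Applying this to $g=g_0,\dots,g_d$, we find a finite set $F\subset\Gamma$ such that
\begin{equation}\label{frames}
\lim_{n\to\omega}\mu_n\big(\{(x,\gamma)\mid x\in X_1\text{ and }\kappa_x^{\mathbf g}=\gamma\kappa^{\mathbf s}_{\gamma^{-1}x}\text{ for some }\mathbf s\in F^{d+1}\}\big)\ge2\varepsilon.
\end{equation}
Choose a compact set $K'\subset\mathrm{Fr}$ such that
$$
X_2=\{x\mid\kappa_x^{\mathbf s}(\mathrm{Fr}\setminus K')<\delta,\text{ for all }\mathbf s\in F^{d+1}\}
$$
has measure at least $1-\varepsilon$. If $(x,\gamma)$ belongs to the set in \eqref{frames} and $\gamma^{-1}x\in X_2$, then $\gamma^{-1}K\cap K'\ne\emptyset$. By properness, this holds only for $\gamma$ in a finite set $F'$. Therefore $\lim_\omega\mu_n(X\times F')\ge\varepsilon$, which contradicts the choice of $b_n$.
\hfill$\blacksquare$

\section{Proofs of Theorems \ref{A} and \ref{B}}\label{S:proof}

{\it Proof of Theorem \ref{B}.} We first fix notation. Put $A=L^\infty(X)$ and $A_0=L^\infty(\mathbb T)$. Let $\cU\cong V$ be the group of characters of $\mathbb T$, which generates $A_0$. The action $\Gamma\car\mathbb T$ is essentially free, since the fixed points of a non-trivial automorphism form a proper closed subgroup.

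Conjugacy of Cartan subalgebras is unaffected by amplification. Replacing $\Lambda\car Y$ by its product with the translation action of a finite cyclic group, we may thus assume that $t\ge1$. Put $B=L^\infty(Y)$ and $\cN=B\rtimes\Lambda$, and denote the canonical unitaries by $v_\lambda$. For $E\subset\Lambda$, we write $P^\Lambda_E$ for the corresponding Fourier projection.

Take an integer $k\ge t$. Put $\tilde A=\mathbb M_k(\mathbb C)\otimes A$, $\tilde M=\tilde A\rtimes\Gamma$ and $p=e_{11}\otimes1$. Then $\cN=q\tilde Mq$, for a projection $q\ge p$, and $M=p\cN p$. After conjugating $B$ and the $v_\lambda$ by a unitary of $\cN$, we have $p\in B$.

Let $\cM=\tilde M\bar\otimes\tilde M=N\rtimes\Gamma$, where $N=\tilde M\bar\otimes\tilde A$. Define $\Delta:\cN\to\cM$ by $\Delta(bv_\lambda)=bv_\lambda\otimes v_\lambda$. We divide the proof into four claims.

{\bf Claim 1.} The group $\Lambda$ is not $(r+1)$-large, and $\Delta(\cU)$ is tight in $N\rtimes\Gamma$.

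{\it Proof of Claim 1.} Put $C=\tilde A\rtimes_r\Gamma$. The C$^*$-algebra $N_0=C\otimes_{\min}\tilde A$ is exact. We check \eqref{coarse} for $Q=\Delta(\cN)$, by the argument of \cite[Lemma 10.2]{IPV10}.

As a right $L(\Lambda)$-module, $L^2(\tilde M)q$ embeds into a multiple of $\ell^2(\Lambda)$. The map $\xi\otimes_By\mapsto(\xi\otimes q)\Delta(y)$ identifies the $\tilde M$-$\cN$-bimodules $L^2(\tilde M)q\otimes_BL^2(\cN)$ and $L^2(\tilde M)q\otimes\ell^2(\Lambda)$. Since $B$ is amenable, they are weakly contained in the coarse bimodule. So the representation of $(C\otimes1)\odot Q^{\op}$ on $L^2(\cM)$ is continuous for the minimal norm. It commutes with the left action of the nuclear algebra $1\otimes\tilde A$, and \eqref{coarse} follows.

Every subgroup of $\Lambda$ gives a Haar subgroup of $\cU(\Delta(\cN))$. Thus the first assertion follows from Theorem \ref{solid}.

If $\chi\in\cU$ has $r$-large stabilizer, then its powers commute with $r$ pairwise commuting non-amenable subgroups of $\{u_g\}_{g\in\Gamma}\subset M$. Theorem \ref{solid}, applied with $Q=\Delta(M)$, shows that $\{\Delta(\chi^n)\}_{n\in\mathbb Z}$ is tight. Finitely many such characters generate a finite index subgroup of $\cU$. So $\Delta(\cU)$ is a finite union of finite products of tight sets.
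\hfill$\square$

For $a=\sum_\lambda b_\lambda v_\lambda\in\cU$, let $\mu_a$ be the probability measure on $\Lambda$ given by $\mu_a(\lambda)=\|b_\lambda\|_2^2/\tau(p)$.

{\bf Claim 2.} There is a set $S\subset\Lambda$ such that $\{v_\lambda\}_{\lambda\in S}$ is tight in $\tilde A\rtimes\Gamma$ and $\mu_a(S)\ge3/4$, for all $a\in\cU$.

{\it Proof of Claim 2.} For $F\subset\Gamma$ we have
$$
\|\Delta(a)-P_F(\Delta(a))\|_2^2=\tau(p)\sum_\lambda\mu_a(\lambda)\|v_\lambda-P_F(v_\lambda)\|_2^2 .
$$
By Claim 1, for each $j\ge1$ there is a finite set $F_j$ for which the sum on the right is at most $4^{-j-1}$, for all $a\in\cU$. Let $S$ consist of those $\lambda$ with $\|v_\lambda-P_{F_j}(v_\lambda)\|_2^2\le2^{-j}$, for all $j\ge 1$. Markov's inequality gives $\mu_a(\Lambda\setminus S)\le\sum_{j\ge1}2^j4^{-j-1}=1/4$.
\hfill$\square$

The next claim is the ultrapower technique of \cite[Theorem 3.1]{Io11} (see also \cite[Theorem 4.1]{DHI16} and \cite[Section 4]{Dr19}). We need a version which takes place inside a prescribed subgroup, so we include a proof.

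{\bf Claim 3.} Assume that $A_0\nprec_{\cN}B$, and let $\Sigma<\Lambda$ satisfy $A_0\prec_{\cN}B\rtimes\Sigma$. Then there is a subgroup $\Sigma'<\Sigma$ such that
$$
A_0\prec_{\cN}B\rtimes\Sigma'\quad\text{and}\quad A_0\prec_{\cN}B\rtimes C_\Sigma(F),\ \text{ for every finite }F\subset\Sigma'.
$$

{\it Proof of Claim 3.} Call a subset of $\Lambda$ {\it negligible} if it is covered by finitely many sets $g\Theta h$, where $\Theta<\Lambda$ and $A_0\nprec_{\cN}B\rtimes\Theta$. Negligible sets form a translation invariant ideal which contains the finite sets.

Since $A_0$ is regular in $M$, Lemma \ref{facts}(1) gives a finite union $T$ of sets $g\Sigma h$ with $\mu_a(T)\ge3/4$, for all $a\in\cU$. Then $\mu_a(S\cap T)\ge1/2$ for all $a\in\cU$, so $S\cap T$ is not negligible by Lemma \ref{facts}(2). Hence some set $g^{-1}Sh^{-1}\cap\Sigma$ is not negligible. Enumerate it as $\{\lambda_n\}_{n\in\mathbb N}$.

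Choose an ultrafilter $\omega$ such that $\{\lambda_n\}_{n\in J}$ is not negligible for any $J\in\omega$. This ultrafilter is free. By Claim 2, the unitary $v=(v_{\lambda_n})\in\cN^\omega$ belongs to $\tilde A^\omega\rtimes\Gamma$. Define the subgroups
$$
\Omega=\{g\in\Lambda\mid n\mapsto\lambda_n^{-1}g\lambda_n\text{ is constant on some }J\in\omega\},\qquad\Sigma'=\Omega\cap\Sigma .
$$
If $F\subset\Sigma'$ is finite, there is $J\in\omega$ such that $\lambda_n\lambda_m^{-1}\in C_\Sigma(F)$, for all $n,m\in J$. So a coset of $C_\Sigma(F)$ is not negligible, which shows that $A_0\prec_{\cN}B\rtimes C_\Sigma(F)$.

Next, we prove that for all $x\in p\cN$ and $\varepsilon>0$ there is a finite set $E\subset\Lambda$ such that
\begin{equation}\label{omega}
\|ax-P^\Lambda_{E\Omega}(ax)\|_2\le2\varepsilon,\quad\text{for all }a\in\cU.
\end{equation}
For $g\in\Lambda$, let $\cK_g\subset L^2(\cN^\omega)$ be the closed span of the elements $bv_gvv_h$, where $b\in B^\omega$ and $h\in\Lambda$. By the definition of $\Omega$, the space $\cK_g$ depends only on $g\Omega$, and different cosets give orthogonal spaces. Each $\cK_g$ is a right $\cN$-module, and $\cK=\bigoplus_{g\in\Lambda/\Omega}\cK_g$ is an $\cN$-$\cN$-bimodule. Let $e_{\cK}$ and $e_E$ be the projections onto $\cK$ and $\sum_{g\in E}\cK_g$. For $y\in\cN$ we have $yv\in\cK$ and
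$$
\|(1-e_E)(yv)\|_2=\|y-P^\Lambda_{E\Omega}(y)\|_2 .
$$

Since $xv\in p(\tilde A^\omega\rtimes\Gamma)q$, there are finitely many $c_i\in A^\omega\subset M^\omega$ and $y_i\in p\cN$ with $\|xv-\sum_ic_iy_i\|_2\le\varepsilon$. The vectors $\xi_i=e_{\cK}(c_i)$ commute with $A$. Thus $\|axv-\sum_i\xi_iay_i\|_2\le\varepsilon$, for all $a\in\cU$. As $e_E$ is right $\cN$-modular,
$$
\|(1-e_E)(axv)\|_2\le\varepsilon+\sum_i\|y_i\|\,\|(1-e_E)\xi_i\|_2 .
$$
Taking $E$ large enough proves \eqref{omega}.

Finally, take $\theta:A_0\to B\rtimes\Sigma$ and a non-zero $x\in p\cN$ with $ax=x\theta(a)$, for all $a\in A_0$. Let $\varepsilon=\|x\|_2/6$ and let $E$ be as in \eqref{omega}. Approximating $x$ by a finite Fourier sum, we find a finite $E'\subset\Lambda$ such that $\|ax-P^\Lambda_{E'\Sigma}(ax)\|_2\le\varepsilon$, for all $a\in\cU$. Hence
$$
\|P^\Lambda_{E\Omega\cap E'\Sigma}(ax)\|_2\ge\|x\|_2/2,\quad\text{for all }a\in\cU .
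$$
The set $E\Omega\cap E'\Sigma$ is a finite union of left cosets of $\Sigma'$. By Theorem \ref{corner}, $A_0\prec_{\cN}B\rtimes\Sigma'$.
\hfill$\square$

{\bf Claim 4.} There is an amenable subgroup $\Sigma<\Lambda$ with $A_0\prec_{\cN}B\rtimes\Sigma$.

{\it Proof of Claim 4.} Assume the contrary. In particular, $A_0\nprec_{\cN}B$. Put $\Sigma_0=\Lambda$. Suppose that $\Sigma_i$ has been defined and satisfies $A_0\prec_{\cN}B\rtimes\Sigma_i$. The subgroup $\Sigma_i'<\Sigma_i$ given by Claim 3 must be non-amenable, so it contains a finitely generated non-amenable subgroup $H_i$. Put $\Sigma_{i+1}=C_{\Sigma_i}(H_i)$. By Claim 3, $A_0\prec_{\cN}B\rtimes\Sigma_{i+1}$.

The subgroups $H_0,\dots,H_r$ obtained in this way commute pairwise, which contradicts Claim 1.
\hfill$\square$

We now apply Theorem \ref{hull} to the amenable algebra $D=B\rtimes\Sigma$ and get $Bp\prec_MA$. By Lemma \ref{facts}(3), the Cartan subalgebras $Bp$ and $A$ are unitarily conjugate in $M$. Therefore $B$ and $A^t$ are unitarily conjugate in $M^t$.
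\hfill$\blacksquare$

\medskip

{\it Proof of Theorem \ref{A}.} The group $G=SO(\qq,\mathbb R)^\circ\cong SO(r,d-r)^\circ$ is simple of real rank $r\ge2$. By \cite{BHC62} and Borel's density theorem, $\Gamma$ is a Zariski dense lattice in $G$. The form $\qq$ identifies the $\Gamma$-modules $V\otimes\mathbb Q$ and $\mathbb Q^d$, where $V$ is the dual of $\mathbb T^d$. Every finite index subgroup of $\Gamma$ is irreducible on $\mathbb Q^d$, and hence ergodic on $\mathbb T^d$.

We first verify the hypothesis of Theorem \ref{B}. By irreducibility, it suffices to find one non-zero rational vector with $r$-large stabilizer. We may assume that $r$ counts the negative squares of $\qq$.

By Meyer's theorem, a rational quadratic space of signature $(2,3)$ is isotropic, so it represents its own discriminant. The orthogonal complement of a representing vector has signature $(2,2)$ and square discriminant. The spin group of this complement is a product of two $\mathbb Q$-forms of $SL_2(\mathbb R)$. Since $d-r>r$, we can successively split off $\lfloor r/2\rfloor$ mutually orthogonal four-dimensional subspaces of this kind from $\mathbb Q^d$. If $r$ is odd, we split off in addition a subspace of signature $(1,2)$.

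We obtain $r$ commuting $\mathbb Q$-subgroups of $SO(\qq)$ whose real points are locally isomorphic to $SL_2(\mathbb R)$. By \cite{BHC62}, each meets $\Gamma$ in a lattice, which is non-amenable. We have used $2r$ dimensions if $r$ is even, and $2r+1$ if $r$ is odd. By the assumption on $d$, some non-zero rational vector is orthogonal to all these subspaces, and its stabilizer is $r$-large.

Let $\mathcal R_\Gamma$ and $\mathcal R_\Lambda$ be the orbit equivalence relations of the two actions. Theorem \ref{B} and \cite{FM75} give $\mathcal R_\Lambda\cong\mathcal R_\Gamma^t$.

Next, we verify the hypothesis of Theorem \ref{furman}. Every vector of $\mathbb Q^d$ lies in a non-degenerate rational line or in a rational hyperbolic plane. It is therefore orthogonal to a non-degenerate indefinite rational subspace of dimension at least $3$. By \cite{BHC62}, every character of $\mathbb T^d$ has infinite stabilizer in $\Gamma$. It follows that the projection of any character onto a mixing subrepresentation of $L^2(\mathbb T^d)$ is zero. So there is no non-zero mixing subrepresentation. By the Howe--Moore theorem, $\Gamma\car\mathbb T^d$ has no quotient $\mathrm{Ad}(G)/\Gamma'$. Thus the two actions are virtually conjugate.

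Finally, assume that $d$ is odd. Then $G$ has trivial center, so $\Gamma$ has no non-trivial finite normal subgroup. Since finite index subgroups act ergodically, $\Gamma\car\mathbb T^d$ is not induced from a proper subgroup. Hence $\Lambda\car Y$ is induced from an action $\Lambda_0\car Y_0$ such that $\Lambda_0/\Lambda_1\car Y_0/\Lambda_1$ is conjugate to $\Gamma\car\mathbb T^d$, for a finite normal subgroup $\Lambda_1<\Lambda_0$. In particular,
$$
\mathcal R_\Gamma^t\cong\mathcal R_\Lambda\cong\mathcal R_\Gamma^n,\quad\text{where }n=[\Lambda:\Lambda_0]\,|\Lambda_1| .
$$
As $r(d-r)$ is even, the $\ell^2$-Betti number of $\Gamma$ in degree $r(d-r)/2$ is finite and non-zero \cite{Bo85}. By D. Gaboriau's proportionality theorem \cite{Ga02}, we get $t=n$.

If $t=1$, then $\Lambda_0=\Lambda$ and $\Lambda_1$ is trivial, which proves (2). If $M^t\cong M$, then both $t$ and $1/t$ are integers, so $t=1$. This completes the proof of (1).
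\hfill$\blacksquare$

\begin{thebibliography}{BHC62}

\bibitem[Bo85]{Bo85} A. Borel, {\it The $L^2$-cohomology of negatively curved Riemannian symmetric spaces}, Ann. Acad. Sci. Fenn. Ser. A I Math. {\bf 10} (1985).

\bibitem[BHC62]{BHC62} A. Borel and Harish-Chandra, {\it Arithmetic subgroups of algebraic groups}, Ann. of Math. {\bf 75} (1962).

\bibitem[Bo12]{Bo12} R. Boutonnet, {\it W$^*$-superrigidity of mixing Gaussian actions of rigid groups}, Adv. Math. {\bf 244} (2013).

\bibitem[BIP18]{BIP18} R. Boutonnet, A. Ioana and J. Peterson, {\it Properly proximal groups and their von Neumann algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 54} (2021).

\bibitem[BO08]{BO08} N. Brown and N. Ozawa, {\it C$^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. {\bf 88}, Amer. Math. Soc., 2008.

\bibitem[CIK13]{CIK13} I. Chifan, A. Ioana and Y. Kida, {\it W$^*$-superrigidity for arbitrary actions of central quotients of braid groups}, Math. Ann. {\bf 361} (2015).

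\bibitem[Dr19]{Dr19} D. Drimbe, {\it Orbit equivalence rigidity for product actions}, Comm. Math. Phys. {\bf 379} (2020).

\bibitem[DHI16]{DHI16} D. Drimbe, D. Hoff and A. Ioana, {\it Prime II$_1$ factors arising from irreducible lattices in products of rank one simple Lie groups}, J. Reine Angew. Math. {\bf 757} (2019).

\bibitem[FM77]{FM77} J. Feldman and C. Moore, {\it Ergodic equivalence relations, cohomology, and von Neumann algebras, II}, Trans. Amer. Math. Soc. {\bf 234} (1977).

\bibitem[FSZ89]{FSZ89} J. Feldman, C. Sutherland and R. Zimmer, {\it Subrelations of ergodic equivalence relations}, Ergodic Theory Dynam. Systems {\bf 9} (1989).

\bibitem[Fu99]{Fu99} A. Furman, {\it Orbit equivalence rigidity}, Ann. of Math. {\bf 150} (1999).

\bibitem[Fur63]{Fur63} H. Furstenberg, {\it A Poisson formula for semi-simple Lie groups}, Ann. of Math. {\bf 77} (1963).

\bibitem[Ga02]{Ga02} D. Gaboriau, {\it Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 95} (2002).

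\bibitem[HPV10]{HPV10} C. Houdayer, S. Popa and S. Vaes, {\it A class of groups for which every action is W$^*$-superrigid}, Groups Geom. Dyn. {\bf 7} (2013).

\bibitem[Io10]{Io10} A. Ioana, {\it W$^*$-superrigidity for Bernoulli actions of property (T) groups}, J. Amer. Math. Soc. {\bf 24} (2011).

\bibitem[Io11]{Io11} A. Ioana, {\it Uniqueness of the group measure space decomposition for Popa's $\mathcal{HT}$ factors}, Geom. Funct. Anal. {\bf 22} (2012).

\bibitem[Io17]{Io17} A. Ioana, {\it Rigidity for von Neumann algebras}, Proceedings of the International Congress of Mathematicians, Rio de Janeiro, 2018.

\bibitem[IPP05]{IPP05} A. Ioana, J. Peterson and S. Popa, {\it Amalgamated free products of weakly rigid factors and calculation of their symmetry groups}, Acta Math. {\bf 200} (2008).

\bibitem[IPV10]{IPV10} A. Ioana, S. Popa and S. Vaes, {\it A class of superrigid group von Neumann algebras}, Ann. of Math. {\bf 178} (2013).

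\bibitem[IM19]{IM19} Y. Isono and A. Marrakchi, {\it Tensor product decompositions and rigidity of full factors}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 55} (2022).

\bibitem[Ka84]{Ka84} R. Kadison, {\it Diagonalizing matrices}, Amer. J. Math. {\bf 106} (1984).

\bibitem[KV15]{KV15} A. Krogager and S. Vaes, {\it A class of II$_1$ factors with exactly two group measure space decompositions}, J. Math. Pures Appl. {\bf 108} (2017).

\bibitem[OAI26]{OAI26} OpenAI, {\it Arithmeticity of twisted finite correspondences for lattices over local fields}, preprint, 2026, github.com/openai/math.

\bibitem[Oz03]{Oz03} N. Ozawa, {\it Solid von Neumann algebras}, Acta Math. {\bf 192} (2004).

\bibitem[OP03]{OP03} N. Ozawa and S. Popa, {\it Some prime factorization results for type II$_1$ factors}, Invent. Math. {\bf 156} (2004).

\bibitem[Pe09]{Pe09} J. Peterson, {\it Examples of group actions which are virtually W$^*$-superrigid}, preprint, arXiv:1002.1745.

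\bibitem[Po01]{Po01} S. Popa, {\it On a class of type II$_1$ factors with Betti numbers invariants}, Ann. of Math. {\bf 163} (2006).

\bibitem[Po03]{Po03} S. Popa, {\it Strong rigidity of II$_1$ factors arising from malleable actions of w-rigid groups, I}, Invent. Math. {\bf 165} (2006).

\bibitem[PV09]{PV09} S. Popa and S. Vaes, {\it Group measure space decomposition of II$_1$ factors and W$^*$-superrigidity}, Invent. Math. {\bf 182} (2010).

\bibitem[PV11]{PV11} S. Popa and S. Vaes, {\it Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of free groups}, Acta Math. {\bf 212} (2014).

\bibitem[PV12]{PV12} S. Popa and S. Vaes, {\it Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. {\bf 694} (2014).

\bibitem[Si55]{Si55} I. M. Singer, {\it Automorphisms of finite factors}, Amer. J. Math. {\bf 77} (1955).

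\bibitem[Va10]{Va10} S. Vaes, {\it One-cohomology and the uniqueness of the group measure space decomposition of a II$_1$ factor}, Math. Ann. {\bf 355} (2013).

\bibitem[Zi84]{Zi84} R. Zimmer, {\it Ergodic theory and semisimple groups}, Monographs in Mathematics {\bf 81}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
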